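\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fix}{\operatorname{Fix}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{Gprob}{Grove's Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\title[Four-manifolds of almost half maximal diameter]{A note on four-manifolds of almost half maximal diameter}
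\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C23}

\begin{document}

\begin{abstract}
We prove that a closed four-manifold with sectional curvature at least $1$ and diameter larger than $\pi/2-\eps$ is homeomorphic to $\sph^4$, $\RP^4$ or $\CP^2$, where $\eps>0$ is a universal constant. Neither a volume bound nor an upper curvature bound is required. This settles, in dimension four, the topological form of Grove's problem on almost half maximal diameter.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold with $\sec\geq 1$ has diameter at most $\pi$, and its topology is understood as soon as the diameter reaches half of this value. If $\diam>\pi/2$, it is homeomorphic to a sphere, by Grove and Shiohama \cite{GS}. If $\diam=\pi/2$, it is a topological sphere or is locally isometric to a rank one symmetric space, by Gromoll and Grove \cite{GG} and Wilking \cite{Wil}. Whether this picture is stable is Problem 12 in the survey \cite{Grv}.

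\begin{Gprob}
Does the list of manifolds with $\sec\geq1$ and $\diam\geq\pi/2$ stay the same when the second condition is relaxed to $\diam>\pi/2-\eps$, for some $\eps=\eps(n)>0$ depending only on the dimension?
\end{Gprob}

Grove formulated the problem up to diffeomorphism. As he points out, it involves no volume bound, so the manifolds may collapse. The following results are closest to ours.

\begin{itemize}
\item In dimensions at most three, all positively curved manifolds are spherical space forms. Thus four is the first dimension of interest.
\item Under an upper curvature bound there are the pinching theorems below $1/4$ of Berger \cite{Ber}, Abresch--Meyer \cite{AM} and Petersen--Tao \cite{PT}, and the work of Durumeric \cite{Dur} on diameter close to $\pi/2$.
\item According to the recent preprint \cite{Dif}, all exotic $7$-spheres have metrics with $\sec\geq1$ and diameter arbitrarily close to $\pi$. In general, then, only a topological statement can be expected.
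\item Yamaguchi \cite{Ya2} described the four-manifolds that collapse under a lower curvature bound. Those that collapse to an interval, for instance, are unions of at most four disk bundles. This allows $\sph^2\times\sph^2$, which does admit positive curvature by Brendle and Hung \cite{BH}.
\end{itemize}

The purpose of this note is to solve the topological form of the problem in dimension four.

\begin{maintheorem}\label{T:main}
There is $\eps>0$ such that every closed Riemannian $4$-manifold with $\sec\geq1$ and $\diam>\pi/2-\eps$ is homeomorphic to $\sph^4$, $\RP^4$ or $\CP^2$.
\end{maintheorem}

One of the two ingredients works in every dimension. In a space of diameter $\pi/2$, call two nonempty subsets \emph{dual} if each is the set of all points at distance $\pi/2$ from the other.

\begin{maintheorem}\label{T:Frankel}
Let closed $n$-manifolds $M_i$ with $\sec\geq1$ converge to a space $X$ of diameter $\pi/2$. Let $A,A'\subset X$ be dual, and let closed sets $A_i\subset M_i$ converge to $A$. Put
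\[
B_i=\{d(\cdot,A_i)\leq\pi/4\},\qquad B_i'=\{d(\cdot,A_i)\geq\pi/4\}.
\]
For large $i$, if $H_s(B_i,\ZZ)\neq0$ and $H_{s'}(B_i',\ZZ)\neq0$, then $s+s'\leq n-1$.
\end{maintheorem}

This extends Frankel's theorem \cite{Fra} to homology classes that may be invisible in the limit. Dual subspaces of $\RP^n$ show that the inequality is sharp. Theorem \ref{T:main} has the following immediate consequence.

\begin{maincorollary}
The diameters of all metrics with $\sec\geq1$ on $\sph^2\times\sph^2$ are bounded by a constant strictly smaller than $\pi/2$.
\end{maincorollary}

Our constant $\eps$ comes from a compactness argument and is not explicit. We do not determine the diffeomorphism type, and we do not solve the problem in dimensions $n\geq5$.

As in the theorem of Hsiang and Kleiner \cite{HK}, the point is to show that $\chi(M_i)\leq3$. We have $\chi(M_i)=\chi(B_i)+\chi(B_i')$, and we prove that each summand is at most $2$. For this we study the spectral sequence of the collapse together with a rescaling argument adapted from Shioya and Yamaguchi \cite{SY,Ya2}; compare also the Euler characteristic formula of Fujioka \cite{Fuj}. If both summands equal $2$, both halves have homology in degree two, which Theorem \ref{T:Frankel} forbids. That theorem is proved by applying a maximum principle to area minimizing cycles. For quantitative Frankel theorems for smooth submanifolds, see \cite{GuW}.

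Section \ref{S:prelim} collects the facts on collapsing that we need, and Section \ref{S:cycles} contains the proof of Theorem \ref{T:Frankel}. The rescaling is set up in Section \ref{S:rescale}. It is applied in Sections \ref{S:three} and \ref{S:two}, and the latter ends with the proof of Theorem \ref{T:main}.

\section{Basics on collapsing}\label{S:prelim}

Our general references for Alexandrov spaces are \cite{BGP,Per,Pet}. We fix a nonprincipal ultrafilter $\omega$. Limits are taken along $\omega$, and ``for large $i$'' means for $\omega$-almost all $i$. By a \emph{limit} we mean a pointed Gromov--Hausdorff limit $Y$, of dimension $m\geq1$, of closed oriented $4$-manifolds $M_i$ with $\sec\geq-1$, together with the sequence $M_i$. For $y\in Y$, we write $y_i$ for points converging to $y$. Coefficients are rational unless specified.

\subsection{Convex sets}\label{SS:convex}
The double $DY$ of an Alexandrov space $Y$ along its boundary has the same lower curvature bound. We set $DY=Y$ if $\partial Y=\emptyset$. In curvature $\geq1$, the points at distance $\geq\pi/2$ from a given set form a locally convex set, which is convex if the diameter of the space is less than $\pi$.

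Let $Y$ have curvature $\geq0$. Then $d(\cdot,\partial Y)$ is concave, and $Y$ deformation retracts onto a \emph{soul}, a compact convex subset without boundary. If a convex Lipschitz function attains its minimum, its downward gradient flow is a $1$-Lipschitz deformation retraction onto the minimum set. If $\partial Y$ is disconnected, then $Y$ is a metric product $[0,\ell]\times Z$ with $\partial Z=\emptyset$. This follows from the splitting theorem in an infinite cyclic cover of $DY$; see also \cite{Ya2}.

In a noncollapsing sequence, Perelman's stability theorem \cite{Ka3} provides homeomorphisms on large balls that are also Gromov--Hausdorff approximations. In a limit of dimension $4$, all spaces of directions are homeomorphic to $\sph^3$ \cite{Ka1}. Since $\RP^2$ does not embed in $\sph^3$, \emph{every closed convex subset of dimension $\leq3$ in such a limit is a topological manifold, possibly with boundary}.

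\subsection{Fibers}
Given $y\in Y$, there is $r_0>0$ such that, for each $r\in(0,r_0)$ and large $i$, the function $d(y_i,\cdot)$ has no critical values in $[r,r_0]$. The closed ball $\bar B(y_i,r)$ is then a manifold with boundary whose topology is independent of $r$. We denote it by $F_y$, omitting $i$. Its Betti numbers are bounded \cite{Gro}, hence constant for large $i$, and we put $e(y)=\chi(F_y)$. We use the following facts.

\begin{enumerate}[(F1)]
\item $F_y$ is homotopy equivalent to a complex of dimension $\leq4-m$ \cite{Ka2}.
\item $\pi_1(F_y)$ is virtually nilpotent \cite{FY,KPT}.
\item The points of $Y$ with tangent cone $\RR^m$, called \emph{regular}, are dense. They lie in a connected open set over which $M_i$ fibers, on any given compact part, with a closed connected orientable $(4-m)$-manifold $F$ as fiber \cite{Ya1}. For regular $y$ we have $F_y\simeq F$.
\end{enumerate}
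In particular, $F=\sph^1$ if $m=3$, and $F$ is $\sph^2$ or $T^2$ if $m=2$.

If $\lambda_i\to\infty$ slowly enough, then $(\lambda_iM_i,y_i)$ converges to the tangent cone $(T,o)$ at $y$, with $F_o=F_y$ and with the same $F$. We call this \emph{passing to the cone}, and identify the space of directions $\Sigma_y$ with the unit sphere of $T$. For $\xi\in\Sigma_y$ we write $b_\xi=\langle\cdot,\xi\rangle$ for the corresponding convex function on $T$.

\subsection{A spectral sequence}
Choose continuous approximations $\varphi_i$ from growing balls of $M_i$ to $Y$. For a precompact open set $O\subset Y$ put $O_i=\varphi_i^{-1}(O)$. For compact $K\subset Y$ define
\[
\HH^*(K)=\varinjlim_{O\supset K}\ \prod_\omega H^*(O_i).
\]
These are vector spaces over the ultrapower of $\QQ$. They satisfy Mayer--Vietoris and are continuous under decreasing intersections. We write $e(K)$ for their Euler characteristic. The presheaf $O\mapsto\prod_\omega H^q(O_i)$ generates a sheaf $\cH^q$ with stalks $\prod_\omega H^q(F_y)$. The sheaf $\cH^0$ is constant of rank one, and there is a spectral sequence
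\begin{equation}\label{E:SS}
E_2^{p,q}=H^p(K,\cH^q)\ \Longrightarrow\ \HH^{p+q}(K).
\end{equation}
To obtain it, take the \v{C}ech spectral sequences of a finite open cover of $K$, form their ultraproduct, and pass to the direct limit over all covers. Both operations are exact. The same construction works with $\ZZ_2$ coefficients. After passing to the cone, $\HH^*(\Sigma_y)$ is the cohomology of $\partial F_y$, and the same holds for any annulus around $o$.

\subsection{Gradient flows}\label{SS:flows}
Suppose that a function on $Y$ is the limit of uniformly Lipschitz and uniformly semiconcave functions on the $M_i$. Then the gradient flows converge \cite{Pet}. Hence, if the flow on $Y$ preserves compact sets $K'\subset K$ and carries $K$ into $K'$ in finite time, then $\HH^*(K)\to\HH^*(K')$ is an isomorphism.

For example, let $y'$ be an inner point of a segment $[y_1,y_2]$. The flow of $\min\{d(y_2,\cdot),d(y_2,y_1)\}$ shows that $\HH^*([y_1,y'])\cong\HH^*(y_1)$. It follows that the stalks along the open segment are all isomorphic, and that
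\begin{equation}\label{E:segment}
e([y_1,y_2])=e(y_1)+e(y_2)-e(y').
\end{equation}

We also need a standard covering argument.

\begin{lemma}\label{L:inj}
For all $y'$ near $y$, the restriction $\cH^1_y\to\cH^1_{y'}$ is injective.
\end{lemma}

\begin{proof}
Let $\alpha_i\in H^1(B(y_i,r))$ be nonzero, with $r<r_0$, and let $d(y,y')<r/100$. Since $\alpha_i$ is nonzero on arbitrarily small balls, it is nonzero on a loop at $y_i$ whose length tends to $0$. This loop has infinite order in the deck group of the cover defined by $\ker\alpha_i$. So in the cover
\[
\vol B(\tilde y_i,r/10)\big/\vol B(y_i,r/20)\to\infty.
\]
If $\alpha_i$ vanished on $B(y_i',\rho)$ for a fixed $\rho<r/100$, this ball would lift injectively. Bishop--Gromov comparison, centered at a lift of $y_i'$, would then bound the quotient above.
\end{proof}

\subsection{Cores}
Let $Y$ be a limit of curvature $\geq0$. A compact convex set $C\subset Y$ is a \emph{core} if
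\begin{enumerate}[(i)]
\item at each $y\in C$ some direction makes an angle $\geq\pi/2$ with all of $\Sigma_yC$, and
\item the preimage $DC\subset DY$ of $C$ is locally convex.
\end{enumerate}
Condition (i) implies $\dim C<\dim Y$. The following is the second ingredient of Theorem \ref{T:main}.

\begin{proposition}\label{P:core}
Every core satisfies $e(C)\leq2$.
\end{proposition}

We prove it in Sections \ref{S:three} and \ref{S:two}, by descending induction on $\dim Y$. The cases are summarized in Table \ref{Table}.

\section{Minimal cycles near dual sets}\label{S:cycles}

In this section we prove Theorem \ref{T:Frankel}, as a consequence of Propositions \ref{P:exist} and \ref{P:distance}. Following White \cite{Wh} (see also \cite{AS}), call a nonempty compact set $Z\subset M$ an \emph{$(s,h)$-set} if it has the following property. Whenever the restriction to $Z$ of a smooth function $\psi$ has a local minimum at $z$, there is an $s$-plane $P\subset T_zM$ with
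\[
\tr_P\Hess\psi\geq-h|\nabla\psi|.
\]
One can take $P\perp\nabla\psi$: apply the definition to $\psi-N(\psi-\psi(z))^2$ and let $N\to\infty$.

\begin{proposition}\label{P:exist}
Let $\Omega\subset M$ be a compact smooth domain whose boundary has principal curvatures $\geq-k$, where $k\geq0$. If $s\geq1$, $H_s(\Omega,\ZZ)\neq0$ and $h>sk$, then $\Omega$ contains an $(s,h)$-set.
\end{proposition}

\begin{proof}
Choose a smooth function $\phi$ with $|\nabla\phi|\leq h$ whose outward normal derivative on $\partial\Omega$ equals $h$. In the metric $e^{2\phi/s}g$ the boundary is strictly convex. Minimize mass for this metric among the integral cycles in $\Omega$ representing a nonzero class \cite{FF}. Projection of a thin collar onto its inner boundary strictly decreases mass, so the support $Z$ of a minimizer lies in the interior of $\Omega$. If $\mu$ is its mass measure for $g$ and $P$ its tangent plane, then
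\begin{equation}\label{E:stationary}
\int e^\phi\big(\operatorname{div}_PV+\langle\nabla\phi,V\rangle\big)\,d\mu=0
\end{equation}
for all vector fields $V$.

Suppose that $\psi|_Z$ has a local minimum at $z$, and that $\tr_P\Hess\psi<-h|\nabla\psi|$ for all $s$-planes at $z$. Adding $d(z,\cdot)^4$, we may assume that the minimum is strict. Near $z$ take $V=\theta(\psi)\nabla\psi$, where $\theta\geq0$ is nonincreasing, positive at $\psi(z)$ and zero slightly above $\psi(z)$, and cut $V$ off away from $Z$. Then the integral in \eqref{E:stationary} is negative, a contradiction.
\end{proof}

\begin{proposition}\label{P:distance}
Let $M^n$ have $\sec\geq1$. Let $Z$ be an $(s,h)$-set and $Z'$ an $(s',h)$-set, with $s+s'\geq n$. If $\ell=d(Z,Z')\in(0,\pi)$, then
\[
2\tan(\ell/2)\leq(s+s'-2)\cot\ell+2h.
\]
\end{proposition}

\begin{proof}
Let $\gamma$ be a shortest geodesic from $Z$ to $Z'$, with endpoints $z,z'$. Identify the tangent spaces along $\gamma$ by parallel transport, and put $w=\dot\gamma$. For small $v,v'$, let $\Psi(v,v')$ be the length of the curve
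\[
t\mapsto\exp_{\gamma(t)}\frac{\sin(\ell-t)\,v+\sin(t)\,v'}{\sin\ell},\qquad 0\leq t\leq\ell.
\]
In normal coordinates at $z$ and $z'$, the smooth function $\Psi$ has a minimum on $Z\times Z'$ at the origin, with gradient $(-w,w)$. For $v,v'\perp w$, the second variation formula gives
\begin{equation}\label{E:second}
D^2\Psi(v,v')\leq(|v|^2+|v'|^2)\cot\ell-\frac{2\langle v,v'\rangle}{\sin\ell},
\end{equation}
where $D^2\Psi$ is regarded as a quadratic form.

Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the zero functions on $Z$ and $Z'$. For each $\tau>0$, it gives quadratic forms $S,S'$ with
\[
S(v)+S'(v')\leq D^2\Psi(v,v')+\tau(|v|^2+|v'|^2)
\]
and with the following property. The pair $(-w,S)$ is a limit of the first and second derivatives of test functions at local minima on $Z$ that tend to $z$, and similarly for $(w,S')$ and $Z'$. Hence there are planes $P,P'\subset w^\perp$, of dimensions $s,s'$, with $\tr_PS\geq-h$ and $\tr_{P'}S'\geq-h$.

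As $s+s'>n-1$, these planes share a unit vector $u$. By \eqref{E:second}, we have $S(u)+S'(u)\leq-2\tan(\ell/2)+2\tau$. Complete $u$ to orthonormal bases of $P$ and $P'$. Each of the other $s+s'-2$ vectors contributes at most $\cot\ell+\tau$ to the traces. Now add up and let $\tau\to0$.
\end{proof}

\subsection*{Proof of Theorem \ref{T:Frankel}}
A point $x\notin A\cup A'$ is at distance less than $\pi/2$ from both sets. So the comparison angle at $x$ between nearest points of $A$ and $A'$ exceeds $\pi/2$. Thus, for each small $t>0$ and large $i$, the function $d(\cdot,A_i)$ has no critical values in $[t,\pi/2-t]$. In particular, the inclusions
\begin{equation}\label{E:retract}
\{d(\cdot,A_i)\leq t\}\subset B_i,\qquad\{d(\cdot,A_i)\geq\pi/2-t\}\subset B_i'
\end{equation}
are homotopy equivalences. Neither $B_i$ nor $B_i'$ has homology in degrees $\geq n$, so we may assume $s,s'\geq1$.

Let $A_i'\to A'$ and put $U=\cos d(\cdot,A_i')$, so that $U''+U\geq0$ along unit speed geodesics. The limit of $U$ is nonnegative and vanishes exactly on $A$. Given $\rho\in(0,1/4)$, we can therefore choose $\eta>0$ such that $\{U<3\eta\}$ lies in the $\rho$-neighborhood of $A_i$ for large $i$. On this open set, Greene--Wu smoothing \cite{GW} gives a smooth function $u$ with $|u-U|<\eta/10$ and $\Hess u\geq-4\eta$. Let $\Omega=\{u\leq c\}$, for a regular value $c\in(\eta,1.1\eta)$.

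A shortest geodesic from $x\in\partial\Omega$ to $A_i$ has length at most $\rho$ and stays in $\{U<3\eta\}$. It ends at a point where $u\leq\eta/5$. Hence
\[
4\eta/5\leq|\nabla u(x)|\,\rho+2\eta\rho^2,\qquad\text{so that}\qquad|\nabla u(x)|\geq\eta/(2\rho).
\]
The principal curvatures of $\partial\Omega$ are thus at least $-8\rho$. By \eqref{E:retract} with $t\ll\eta$, we have $H_s(\Omega,\ZZ)\neq0$. Proposition \ref{P:exist} yields an $(s,9n\rho)$-set within distance $\rho$ of $A_i$. In the same way we find an $(s',9n\rho)$-set within distance $\rho$ of $A_i'$. Their distance differs from $\pi/2$ by at most $3\rho$. If $s+s'\geq n$ and $\rho$ is small in terms of $n$, this contradicts Proposition \ref{P:distance}.\qed

\section{Rescaling at a cone point}\label{S:rescale}

In this section $y$ is a point of an $m$-dimensional limit such that $\Sigma=\Sigma_y$ has diameter $\leq\pi/2$, and $\eta\in\Sigma$ is a fixed direction. We pass to the cone $T$, on which all $b_\xi$ are nonnegative. Choose a finite $\pi/4$-dense set $\Xi\subset\Sigma$ that contains $\eta$ and any other prescribed directions. As $\dim\Sigma=m-1$, we can make $\Xi$ so large that it has no noncontracting map to a space of curvature $\geq1$ and dimension $\leq m-2$.

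For $\xi\in\Xi$, lift $b_\xi$ to $M_i$ as a constant minus the distance from a point far out on the ray $\xi$. We let these points go to infinity slowly, and keep the notation $b_\xi$. By Toponogov's theorem there are $\eps_i\to0$ such that, on $B(o_i,10)$, we have $b_\xi''\geq-\eps_i$ along unit speed geodesics, and
\begin{equation}\label{E:critical}
b_\xi(z)-b_\xi(x)\leq\eps_i\,d(x,z)^2\quad\text{whenever $z$ is critical for $d(x,\cdot)$.}
\end{equation}

Let $\Lambda_i\to\infty$ slowly, with $\Lambda_i\eps_i\to0$, and let $x_i$ be a minimum point of
\begin{equation}\label{E:center}
\Lambda_ib_\eta+\sum_{\xi\in\Xi}b_\xi
\end{equation}
on $\bar B(o_i,1)$. Then $x_i\to o$. We normalize $b_\xi(x_i)=0$ and write $r=d(x_i,\cdot)$. Given $\delta_i\to0$, let $(Y',x)$ be the limit of $(\delta_i^{-1}M_i,x_i)$, which has curvature $\geq0$. The functions $b_\xi/\delta_i$ converge to convex functions on $Y'$, again denoted $b_\xi$.

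\begin{lemma}\label{L:rescale}
The following hold.
\begin{enumerate}[a.]
\item From each point of $Y'$ there are rays $\gamma_\xi$, $\xi\in\Xi$, along which $b_\xi$ grows at unit speed, and $\angle(\gamma_\xi,\gamma_{\xi'})\geq d(\xi,\xi')$. The rays from $x$ can be chosen with $b_\eta(\gamma_\xi(t))\leq t\cos d(\xi,\eta)$.
\item $b_\eta\geq0$ on $Y'$. So $K=\{b_\eta=0\}$ is convex, $K\simeq Y'$, and $\dim K<\dim Y'$.
\item $\dim Y'\geq m$. The inequality is strict if $r$ has critical points $z_i$ such that $r(z_i)/\delta_i$ has a finite positive limit.
\item If $r$ has no critical values in $(\delta_i,1]$, then $Y'$ contains a core $C\simeq Y'$ on which all $b_\xi$ are constant. Moreover, restriction induces an isomorphism $\prod_\omega H^*(F_y)\cong\HH^*(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a. Take limits of shortest geodesics to the far points. The angle estimate is Toponogov's theorem, and the last assertion follows from the almost convexity of $b_\eta$.

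b. Minimality of $x_i$ gives $\Lambda_ib_\eta\geq-|\Xi|\,r$. The set $K$ has empty interior by part a.

c. By part a, $\Sigma_x$ contains a noncontracted copy of $\Xi$, so $\dim Y'\geq m$. By \eqref{E:critical} and almost convexity, $b_\xi\leq2\eps_ir(z_i)^2$ on a segment $[x_i,z_i]$ for all $\xi$. The function \eqref{E:center} is nonnegative there and $\Lambda_i\eps_i\to0$. Hence every $b_\xi$ vanishes on the limit segment. At its midpoint, all the rays $\gamma_\xi$ are then orthogonal to the segment. The directions orthogonal to it form a space of curvature $\geq1$ and dimension $\dim Y'-2$, and so $\dim Y'-2>m-2$.

d. Let $f_0$ be the limit of the functions $\rho_i-d(\cdot,\partial B(x_i,\rho_i))$ on $\delta_i^{-1}M_i$, where $\rho_i\to\infty$ slowly. It is convex and grows at unit speed along all rays from $x$. So it is proper and grows linearly. Therefore $f=f_0+\sum\lambda_\xi b_\xi$ is proper for small $\lambda_\xi>0$. The minimum of $f$ is a concave function of $(\lambda_\xi)$. Choose $(\lambda_\xi)$ at a point of differentiability. Then each $b_\xi$ is constant on the minimum set $C$ of $f$, which gives condition (i).

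Each of $f_0$ and $b_\xi$ agrees, below any level $t$, with $t$ minus the distance to its $t$-superlevel set. Letting $t\to\infty$, we see that its extension to $DY'$ is convex. This gives (ii). By Section \ref{SS:flows}, all sublevel sets of $f$ have the same $\HH^*$ as $C$. They are cofinal with the balls $\bar B(x,R)$, $R>1$, whose lifts are homotopy equivalent to $F_y$.
\end{proof}

\begin{lemma}\label{L:point}
If Proposition \ref{P:core} holds in dimensions greater than $m$, then $e(y)\leq2$.
\end{lemma}

\begin{proof}
If $r$ has no critical values in $(0,1]$, then $F_y$ is contractible. Otherwise let $\delta_i$ be the largest one. Then $\delta_i\to0$, and parts c and d of Lemma \ref{L:rescale} apply.
\end{proof}

The next lemma transports information between the scales $\delta_i$ and $1$.

\begin{lemma}\label{L:flow}
Suppose that $r$ has no critical values in $(\delta_i,1]$. Then on $\{2\delta_i\leq r\leq1\}$ there is a smooth vector field $V$ along which $r$ strictly decreases and each function $\max\{b_\xi/r+\eps_ir,\ 2\eps_i\}$ is nonincreasing.
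\end{lemma}

\begin{proof}
Write $b=b_\xi$ and $\eps=\eps_i$. At a given point, let $\Uparrow$ be the set of directions of shortest geodesics to $x_i$. Each $u\in{\Uparrow}$ satisfies $db(u)\leq-b/r+\eps r/2$. As $db$ is convex, so does every vector in the convex hull of $\Uparrow$. This hull misses the origin. Its shortest vector, scaled down slightly, therefore satisfies
\[
|V|<1,\qquad\langle V,u\rangle>0\ \text{ for all }u\in{\Uparrow},\qquad db_\xi(V)<-b_\xi/r+\eps r\ \text{ for all }\xi.
\]
These conditions are convex, and they are open by semicontinuity. So a partition of unity gives a smooth field satisfying them. Put $a=-dr(V)\in(0,1)$. At a point where $b+\eps r^2=\lambda r$ with $\lambda\geq2\eps$, we get
\[
d(b+\eps r^2-\lambda r)(V)<-(1-a)(\lambda-2\eps r)\leq0.
\]
Thus the flow of $V$ preserves $\{b/r+\eps r\leq\lambda\}$ for every $\lambda\geq2\eps$.
\end{proof}

\section{Limits of dimension three and four}\label{S:three}

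Here we prove Proposition \ref{P:core} for $\dim Y\geq3$. The main step is Proposition \ref{P:fixed}.

Let $\dim Y=3$. By (F1), $\cH^q=0$ for $q\geq2$. By (F3) and Lemma \ref{L:inj}, the stalks of $\cH^1$ have rank at most one, the set
\[
\Fix=\{y\in Y:\cH^1_y=0\}
\]
is closed, and $\cH^1$ is locally constant on its complement. (For collapse along a circle action, $\Fix$ is the image of the fixed point set.) By (F1), $F_y$ is contractible when $y\in\Fix$.

We also have $\partial Y\subset\Fix$. Otherwise, after passing to the cone at some $y\in\partial Y$, the sheaf $\cH^1$ would be constant on the disk $\Sigma_y$. Then \eqref{E:SS} would give $H^3(\partial F_y)=0$, although $\partial F_y$ is closed and orientable.

\begin{proposition}\label{P:fixed}
Let $\dim Y=3$ and $y\in\Fix\setminus\partial Y$. Then $\diam\Sigma_y\leq\pi/2$, and no point of $\Sigma_y$ is at distance $\pi/2$ from two different points.
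\end{proposition}

\begin{proof}
Pass to the cone and write $\Sigma=\Sigma_y$. Since $F_y$ is contractible, $\partial F_y$ is an integral homology sphere. The spectral sequence \eqref{E:SS} with $\ZZ_2$ coefficients gives $H^1(\Sigma,\ZZ_2)=0$, so $\Sigma$ is a $2$-sphere. With rational coefficients, it shows that $d_2:H^0(\Sigma,\cH^1)\to H^2(\Sigma)$ is onto. So $\cH^1$ has a nonzero section over $\Sigma$, and likewise over every annulus. By Lemma \ref{L:inj} this section vanishes nowhere. Over a compact set with $H^2=0$ it lifts to a class in $\HH^1$, and we conclude:
\begin{enumerate}
\item[$(\ast)$] Let $D\subset T\setminus\{o\}$ be compact with $H^2(D)=0$, and let $y'\in D$. There are a neighborhood $O$ of $D$ and loops $c_i\subset M_i$, converging to $y'$, that do not bound rationally in $O_i$.
\end{enumerate}

\smallskip
\emph{Step 1: the diameter.} Suppose that $\diam\Sigma>\pi/2$. Then $b_\eta(y')<0$ for some $\eta\in\Sigma$ and $y'\in T$. The convex function $b_\eta$ decreases linearly along a ray, so the gradient of $-b_\eta$ is bounded away from zero. Fix $R>d(o,y')$. In finite time, the flow of $-b_\eta$ carries $\bar B(o,R)$ into
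\[
D=\{b_\eta\leq b_\eta(y')/2\}\cap\bar B(o,R')
\]
for a suitable $R'$, and the orbit of $y'$ stays in $D$ during this time. The set $D$ is convex in the cone, hence contractible, and it misses $o$. The loop $c_i$ from $(\ast)$ bounds in the contractible ball $B(o_i,R)$. Applying the lifted flow, we find that it bounds in $O_i$, a contradiction.

\smallskip
Now assume that $\eta\in\Sigma$ is at distance $\pi/2$ from $a_1$ and $a_2$, with $\theta=d(a_1,a_2)>0$. We use Section \ref{S:rescale} with $\eta,a_1,a_2\in\Xi$, and put $b_j=b_{a_j}$ and $G=\max\{b_\eta,b_1,b_2\}$.

\smallskip
\emph{Step 2: a growth estimate.} There is $\kappa=\kappa(\theta)>0$ with the following property. Let $\Sigma'$ have curvature $\geq1$, dimension $\leq2$ and diameter $\leq\pi/2$. Let $\eta',a_1',a_2'\in\Sigma'$ satisfy $d(\eta',a_j')=\pi/2$ and $d(a_1',a_2')\geq\theta$. Then for every $v\in\Sigma'$, one of these three points has $\cos d(v,\cdot)\geq2\kappa$.

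If not, compactness gives such a configuration with $v$ at distance $\pi/2$ from all three points. By convexity, every point of a segment $[v,\eta']$ is at distance $\pi/2$ from every point of a segment $[a_1',a_2']$. Join the midpoint of $[a_1',a_2']$ to the points of $[v,\eta']$. This gives infinitely many directions orthogonal to $[a_1',a_2']$, which is impossible in dimension $\leq2$.

\smallskip
\emph{Step 3: a four-dimensional rescaling.} Let $\mathcal K$ be the class of pointed $3$-dimensional spaces of curvature $\geq0$, without boundary, in which the ball of each radius $\rho$ around the base point has volume at least $\vol B_T(o,\rho)$. Every $3$-dimensional rescaled limit $(Y',x)$ obeys this volume bound. Indeed, contracting along geodesics to $x_i$ gives a noncontracting map $B_T(o,\rho)\to B(x,\rho)$.

By compactness and stability, there is $\tau>0$ with two properties. First, the unit ball of $\RR^4$ is not $\tau$-close to the unit ball of any member of $\mathcal K$. Second, let a $3$-dimensional space of curvature $\geq0$ obey the volume bound. If its unit ball is $\tau$-close to that of a member of $\mathcal K$, then it has no boundary in the concentric ball of radius $1/2$.

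Call $\rho\in(0,1]$ \emph{good} for $M_i$ if $\rho^{-1}B(x_i,\rho)$ is $\tau$-close to the unit ball of a member of $\mathcal K$, and $G\geq\kappa\rho$ on $\{r=\rho\}$. Very small radii are not good. Let $\delta_i>0$ be the supremum of the radii that are not good. By Step 2 applied to $\Sigma$, we have $\delta_i\to0$. By \eqref{E:critical}, $r$ has no critical values in $(\delta_i,1]$. The resulting limit $Y'$ satisfies
\begin{equation}\label{E:growth}
G\geq\kappa r\quad\text{on }\{r\geq1\}.
\end{equation}

We claim that $\dim Y'=4$. Otherwise $\dim Y'=3$ by Lemma \ref{L:rescale}c. All radii above $\delta_i$ are good, so $Y'$ has no boundary and $Y'\in\mathcal K$. By Lemma \ref{L:rescale}c again, $r$ has no critical values comparable to $\delta_i$. Hence $F_x\simeq F_y$ and $x\in\Fix$. Step 1 gives $\diam\Sigma_x\leq\pi/2$. Apply Step 2 to the directions of $\gamma_\eta,\gamma_{a_1},\gamma_{a_2}$ at $x$. By convexity of the $b_\xi$, it follows that $G\geq2\kappa r$ on all of $Y'$. But then all radii in $[\delta_i/2,2\delta_i]$ are good for large $i$, contrary to the definition of $\delta_i$.

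By stability, $Y'\simeq F_y$. So $K=\{b_\eta=0\}$ is a contractible manifold of dimension $k\leq3$, possibly with boundary. It contains the ray $\gamma=\gamma_{a_2}$ from $x$.

\smallskip
\emph{Step 4: cycles in $K$.} Put $Q_R=K\cap\{r=R,\ b_2\leq R\cos\theta\}$. We claim that, for large $R$, every $1$-cycle in $K$ sufficiently close to $Q_R$ bounds rationally in $K\setminus B(x,2)$.

The Borel--Moore homology of $K$ satisfies $H_2^{BM}(K)\cong H^{k-2}(K,\partial K)$. Suppose first that this group vanishes. The groups $H_1(K\setminus B(x,R))\cong H_2(K,K\setminus B(x,R))$ form an inverse system with finite-dimensional images and with limit $H_2^{BM}(K)=0$. So the image in $H_1(K\setminus B(x,2))$ vanishes for large $R$, as required.

In the remaining case, either $K$ is a topological plane, or $k=3$ and $\partial K$ is disconnected. Either way, $K=[0,\ell]\times Z$ with $\ell\geq0$ and $Z$ a topological plane. Let $Z_0\subset Z$ be the projection of $\gamma\cup(K\cap\bar B(x,2))$. It is closed, connected and unbounded, so $H_1(Z\setminus Z_0)=0$. Since $b_2=r$ along $\gamma$ and $\cos\theta<1$, the projection of $Q_R$ misses $Z_0$ for large $R$. This proves the claim. As the images in homology are finitely generated, the bounding chains can be taken in one fixed compact set.

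\smallskip
\emph{Step 5: the contradiction.} In $T$, let
\[
D=\{1/4\leq r\leq1/2,\ \max(b_1,b_2)\geq\kappa r/2\}.
\]
This is the product of an interval and a closed subset of $\Sigma\setminus\{\eta\}$, so $H^2(D)=0$. Let $y'$ be the point of the ray $a_1$ with $r=1/3$, and take $c_i$ and $O$ from $(\ast)$. Move $c_i$ inward along the field $V$ of Lemma \ref{L:flow}, to a loop $c_i'\subset\{r=R\delta_i\}$. By that lemma, the rescaled loops $c_i'$ accumulate only on $Q_R$.

Using stability, the retraction onto $K$ and Step 4, we see that $c_i'$ bounds a rational chain which, after rescaling, accumulates only on a compact subset of $K\setminus B(x,2)$. There $b_\eta=0$, so $\max(b_1,b_2)\geq\kappa r$ by \eqref{E:growth}. Now move this chain outward along $V$ to $\{r=1/2\}$. By Lemma \ref{L:flow} it lands in $O_i$ for large $i$. Its boundary is the outward image of $c_i$, which is homotopic to $c_i$ in $O_i$ by the same lemma. This contradicts $(\ast)$.
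\end{proof}

\subsection*{Proof of Proposition \ref{P:core} for $\dim Y\geq3$}
If $\dim Y=4$, then $e(C)=\chi(C)$ by (F1) and \eqref{E:SS}. The soul of $C$ is a closed manifold of dimension $\leq3$, by Section \ref{SS:convex}. Hence $\chi(C)\leq2$.

Let $\dim Y=3$. On $C$, the sheaf $\cH^1$ is a rank one local system on $C\setminus\Fix$, extended by zero. In each case below $C\cap\Fix$ turns out to be a subcomplex of $C$, so \eqref{E:SS} gives
\begin{equation}\label{E:fix}
e(C)=\chi(C)-\chi(C,C\cap\Fix)=\chi(C\cap\Fix).
\end{equation}
If $C$ is a point or $C\subset\partial Y$, this is at most $2$. So assume that neither holds. By concavity of $d(\cdot,\partial Y)$, we then have $C\cap\partial Y\subset\partial C$. By condition (i) and Proposition \ref{P:fixed}, a point $y\in C\setminus\partial Y$ can lie in $\Fix$ only if $\Sigma_yC$ is a single point.

If $\dim C=1$, it follows that $C\cap\Fix$ consists of endpoints of $C$, so $e(C)\leq2$. If $\dim C=2$, it follows that $C\cap\Fix=C\cap\partial Y$. We may assume that this set is nonempty, so that $\chi(C)\leq1$. By condition (ii), $DC$ is a compact surface of curvature $\geq0$. The Mayer--Vietoris sequence of $DC$ shows that $C\cap\partial Y$ has finitely many components, and that
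\[
\chi(C\cap\partial Y)=2\chi(C)-\chi(DC)\leq2.\eqno\qed
\]

\section{Limits of dimension one and two}\label{S:two}

In this section we finish the proof of Proposition \ref{P:core} and deduce Theorem \ref{T:main}. In dimension two, everything follows from the two local statements below.

\begin{lemma}\label{L:half}
If the tangent cone at $y$ is a half-plane, then $e(y)=\chi(F)/2\geq0$ and $b_2(F_y)=0$.
\end{lemma}

\begin{proof}
Pass to the cone. By Section \ref{SS:flows}, the stalks at both ends of $\Sigma_y=[0,\pi]$ are isomorphic to the stalk at the vertex. The inner points are regular. Mayer--Vietoris gives $0=\chi(\partial F_y)=2e(y)-\chi(F)$. It also identifies $H^3(\partial F_y)\neq0$ with the quotient of $H^2(F)$ by the images of the two end stalks. These images therefore vanish.

By Lemma \ref{L:inj}, the first cohomology of an end then embeds in $H^1(F)$ as an isotropic subspace. So $b_1(F_y)\leq b_1(F)/2$, and $b_2(F_y)=e(y)-1+b_1(F_y)\leq0$.
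\end{proof}

\begin{proposition}\label{P:corner}
Let $\dim Y=2$ and $y\in Y$. Then $e(y)\leq2$. If $e(y)=2$ and $\diam\Sigma_y\geq\pi/2$, then $y\notin\partial Y$ and $F=\sph^2$.
\end{proposition}

\begin{proof}
Pass to the cone $T$. For the second assertion it suffices to find
\begin{itemize}
\item a point $y'\neq o$, lying on $\partial T$ if $\partial T\neq\emptyset$, and
\item a ring homomorphism from the cohomology of $F_{y'}$ to a graded ring with trivial degree one part, which is nonzero in degree two.
\end{itemize}
Indeed, Lemma \ref{L:half} then shows that $y'$ is regular, and the cup product excludes $F=T^2$.

Suppose first that $\diam\Sigma_y>\pi/2$. Choose $\eta$ such that $b_\eta$ takes negative values, and take it to be an endpoint if $\Sigma_y$ is an interval. The flow of $-b_\eta$ moves $o$ to a point $y'\neq o$, which lies on $\partial T$ if $\partial T\neq\emptyset$. The lifted flow exhibits $F_y$ as a homotopy retract of $F_{y'}$. So $b_2(F_y)\leq1$ and $e(y)\leq2$. If equality holds, then $b_1(F_y)=0$ and $b_2(F_y)=1$, and we have the desired homomorphism.

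If $\diam\Sigma_y\leq\pi/2$, then $e(y)\leq2$ by Lemma \ref{L:point}. It remains to treat the case where $e(y)=2$ and $d(\xi,\eta)=\pi/2$ for some $\xi,\eta\in\Sigma_y$. If $\Sigma_y$ is an interval, these are its endpoints. Take $\xi,\eta\in\Xi$, and let $\delta_i$ be the largest critical value of $r$ in $(0,1]$. Then $\dim Y'\geq3$, and the core $C$ of Lemma \ref{L:rescale}d has $e(C)=2$. Let $\gamma=\gamma_\xi$ be the ray from $x$. We claim that there is $c>0$ such that, for all large $R$, some compact set $Q\subset B(\gamma(R),c)$ satisfies
\begin{equation}\label{E:Q}
\HH^1(Q)=0,\qquad\text{and}\qquad\textstyle\prod_\omega H^2(F_y)\to\HH^2(Q)\ \text{ is nonzero.}
\end{equation}

Granting this, let $y'$ be the point of the ray $\xi$ with $r=1/2$. Near $Q$ the ratio $b_\xi/r$ is as close to $1$ as we like, if $R$ is large. By Lemma \ref{L:flow}, the outward flow deforms the lift of a neighborhood of $Q$ into $F_{y'}$. So the map in \eqref{E:Q} factors through the cohomology of $F_{y'}$, and we are done. We now prove the claim.

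\smallskip
\emph{The case $\dim Y'=4$.} The soul of $Y'$ is a closed manifold of dimension $\leq3$ with Euler characteristic $2$, so it is $\sph^2$. Thus $K=\{b_\eta=0\}$ is homotopy equivalent to $\sph^2$. It is a manifold of dimension $\leq3$, and it is noncompact because it contains $\gamma$. Hence $\dim K=3$.

The double $DK$ is an open $3$-manifold of curvature $\geq0$ that retracts onto $K$. Its soul is a closed manifold of dimension $\leq2$ with $\pi_2\neq0$ and $H_2\neq0$, hence a $2$-sphere. By Poincar\'e duality $H^1_c(DK)\neq0=H^1(DK)$, so $DK$ has at least two ends. By the splitting theorem, $DK=S\times\RR$ with $S$ a $2$-sphere. As $K$ is not contractible, it is the product of $S$ with a line or a half-line. Let $Q$ be the copy of $S$ through $\gamma(R)$.

\smallskip
\emph{The case $\dim Y'=3$.} All $b_\zeta$, $\zeta\in\Xi$, are constant on $C$. So at each point of $C$ at least three different directions make an angle $\geq\pi/2$ with $\Sigma C$. At a regular inner point of a $2$-dimensional $C$ there could be only two, and therefore $\dim C\leq1$. By \eqref{E:fix}, $C$ is a segment which meets $\Fix$ exactly in its two endpoints. By Proposition \ref{P:fixed}, applied to the direction of $C$, both endpoints lie in $\partial Y'$.

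Now $Y'\simeq C$ is contractible, while $DY'\simeq DC$ is a circle. So $\partial Y'$ is disconnected, and $Y'=[0,\ell]\times Z$ with $Z$ a topological plane. All spaces of directions in this product have diameter $\pi$, so $\Fix=\partial Y'$ by Proposition \ref{P:fixed}.

Let $\Delta\subset Z$ be a large closed disk. By \eqref{E:SS}, the group $\HH^2([0,\ell]\times\Delta)$ has rank one and restricts isomorphically to each segment $[0,\ell]\times\{z\}$, $z\in\Delta$. These segments have $\HH^1=0$. The group $\prod_\omega H^2(F_y)$ maps nontrivially to $\HH^2(C)$, hence also to $\HH^2([0,\ell]\times\Delta)$. So we can take for $Q$ the segment through $\gamma(R)$.
\end{proof}

\subsection*{Proof of Proposition \ref{P:core} for $\dim Y\leq2$}
Let $\dim Y=2$. If $C$ is a point, apply Proposition \ref{P:corner}. If $C$ is a circle, then $e(C)=0$ by \eqref{E:segment}. Suppose that $C=[y_1,y_2]$, and let $y'$ be an inner point of it. The tangent cone at $y'$ is a plane or a half-plane, so $e(y')\geq0$. By \eqref{E:segment}, we are done if $e(y_1)\leq1$ and $e(y_2)\leq1$.

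Assume then that $e(y_1)=2$. Condition (i) gives $\diam\Sigma_{y_1}\geq\pi/2$. By Proposition \ref{P:corner}, $y_1\notin\partial Y$ and $F=\sph^2$. Then $y'$ is regular and $e(y')=2$. Hence $e(C)=e(y_2)\leq2$.

If $\dim Y=1$, then $C$ is a point $y$. Either $y$ is regular and $e(y)=\chi(F)=0$, or $\Sigma_y$ is a single point and Lemma \ref{L:point} applies.\qed

\subsection*{Proof of Theorem \ref{T:main}}
We first show that $\chi(M)\leq3$ for simply connected $M$, if $\eps$ is small. Otherwise there are simply connected $4$-manifolds $M_i$ with $\sec\geq1$, $\chi(M_i)\geq4$ and $\diam M_i>\pi/2-1/i$. By \cite{GS}, we have $\diam M_i\leq\pi/2$. So the $M_i$ have a limit $X$ of diameter $\pi/2$.

Choose $q\in X$ such that $A=\{d(\cdot,q)=\pi/2\}$ is nonempty, and let $A'=\{d(\cdot,A)=\pi/2\}$. These sets are dual, and both are cores. Indeed, they are convex, and condition (i) holds by angle comparison for the direction to any point of the dual set. Condition (ii) holds because $DA$ is the set of points of $DX$ at distance $\geq\pi/2$ from $DA'$, and vice versa.

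Define $B_i$ and $B_i'$ as in Theorem \ref{T:Frankel}. For large $i$ they are connected topological $4$-manifolds, and their common boundary is a closed $3$-manifold. By \eqref{E:retract} and Proposition \ref{P:core},
\[
4\leq\chi(M_i)=\chi(B_i)+\chi(B_i')=e(A)+e(A')\leq4.
\]
So $\chi(B_i)=\chi(B_i')=2$, which forces $b_2(B_i)\geq1$ and $b_2(B_i')\geq1$. This contradicts Theorem \ref{T:Frankel}.

By Freedman \cite{Fre}, a smooth closed simply connected $4$-manifold with $\chi\leq3$ is homeomorphic to $\sph^4$ or $\CP^2$. If $M$ is not simply connected, then it is nonorientable with $\pi_1(M)=\ZZ_2$, by Synge's theorem. Its universal cover satisfies the same hypotheses, so $2\chi(M)\leq3$ and $\chi(M)=1$. A smooth manifold with these invariants is homeomorphic to $\RP^4$ \cite{HKT}.\qed

\begin{table}[!htb]
\begin{center}
\renewcommand{\arraystretch}{1.15}
$
\begin{array}{|c|c||c|}\hline
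\dim Y & C & e(C)\\ \hline\hline
4 & \dim C\leq3 & \chi(\text{soul of }C)\\ \hline
3 & \dim C\leq2 & \chi(C\cap\Fix)\\ \hline
2 & \text{segment }[y_1,y_2] & e(y_1)+e(y_2)-e(y')\\
  & \text{circle} & 0\\ \hline
\leq2 & \text{point }y & e(y)\\ \hline
\end{array}
$
\end{center}
\caption{The Euler characteristic of a core.}\label{Table}
\end{table}

\end{document}
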